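\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wel}{\textsc{Wel}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\Far}{\mathrm{Far}}
\newcommand{\stay}{\mathsf{stay}}
\newcommand{\free}{\mathsf{free}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\Alloc}{\mathcal{F}}
\newcommand{\Mech}{\mathcal{M}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Dominant-Strategy Black-Box Mechanism Design with Priors:\\ Polynomial Time and Almost Constant Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of turning an arbitrary allocation algorithm into a dominant-strategy mechanism while preserving its expected welfare. There are $n$ single-parameter agents with independent values. The feasibility constraint is downward-closed and allows any one agent to be served alone, but is otherwise unknown. The best known polynomial-time reduction loses a factor of $O(\log n)$, and Gergatsouli, Lucier, and Tzamos asked whether a constant is possible.

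Our main result is a polynomial-time reduction that loses a factor of $2^{O(\log^* n)}$. More generally, for every $r\ge 1$ we lose a factor of $2^{O(r)}$ in time $n^{O(\log^{(r)} n)}$, where $\log^{(r)}$ is the $r$-fold iterated logarithm. In particular, a constant factor is achievable in time $n^{O(\log\log\log n)}$. The mechanisms are exactly truthful in expectation on every input. They need only samples from the priors, and values may be unbounded.
\end{abstract}

\section{Introduction}

Can a designer solve an allocation problem first and attend to incentives afterwards? A black-box reduction makes this possible. It receives oracle access to an allocation algorithm and simulates an incentive compatible mechanism of comparable quality. The reduction is not told the feasibility constraint, so it has to assemble its outcomes from those that the algorithm returns.

For welfare maximization with single-parameter agents, two answers are well known. Hartline and Lucier~\cite{HL10} gave an essentially lossless reduction when both truthfulness and welfare are evaluated in expectation over a product prior. Chawla, Immorlica, and Lucier~\cite{CIL12} proved that a polynomial loss is unavoidable when both are evaluated in the worst case. Both papers raise the intermediate problem, in which truth-telling must be a dominant strategy but welfare is averaged over the prior. Such a mechanism uses the prior for its performance alone, and remains truthful if the prior is wrong.

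Gergatsouli, Lucier, and Tzamos~\cite{GLT19} showed that maximal-in-distributional-range mechanisms lose a polynomial factor in this problem, even under downward-closed constraints. They conjectured that general dominant-strategy reductions are impossible as well. For downward-closed constraints, they observed that the work of Babaioff, Lavi, and Pavlov~\cite{BLP09} gives a loss of $O(\log n)$, and they closed by asking whether this can be improved to a constant.

\subsection{Our Results}

We show that, in downward-closed environments, the logarithm can be removed almost entirely. For every $r\geq 1$, Theorem~\ref{thm:main} gives a dominant-strategy transformation with
\[
\text{welfare loss } 2^{O(r)} \qquad\text{and}\qquad \text{running time } n^{O(\log^{(r)} n)},
\]
where the hidden constants are absolute. Taking $r=\log^* n$ gives \emph{polynomial time and loss $2^{O(\log^* n)}$}, which grows more slowly than any fixed iterate of the logarithm. Taking $r$ constant gives \emph{constant loss in almost polynomial time}. We do not obtain constant loss and polynomial time together. However, any negative answer to the question of~\cite{GLT19} would have to fit below both of these bounds. In particular, their exponential query lower bound has no dominant-strategy analogue in our setting, even for constant-factor approximation.

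An example shows the difficulty. Each agent has one of $k=\Theta(\log n)$ levels. Level $\ell$ has probability about $2^{-\ell}$ and value $2^{\ell/2}$, and the algorithm serves it with probability proportional to $2^{\ell/2}$. All levels then contribute equally to the welfare. Suppose also that, for each profile of the other agents, the algorithm serves agent $i$ at no more than one level. Pooling all types above a fixed threshold keeps an $O(1/k)$ fraction of the welfare. So does discarding every allocation that violates monotonicity. To do better, a high type should be presented to the algorithm as whichever lower type would win. But all agents do this at once, and each substitution depends on the other reports. A change in $i$'s report therefore changes the other agents' substitutions, which can change the level at which $i$ wins.

Our main idea is to make use of this feedback. We give one rule that performs the substitutions, and it succeeds when the feedback is weak. When the feedback is strong, an agent can influence her own allocation through the substitutions made for others. A second rule simulates many rounds of substitutions on fictitious reports and lets each agent use that influence in her favor. This multiplies her probability of service by $\Omega(k)$, which pays for using a single random threshold. Together, the two rules reduce a problem with $k$ levels to problems with $O(\log k)$ levels, at the cost of a constant factor.

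Each application of this step multiplies the number of queries, so a direct implementation takes time $n^{O(\log^* n)}$. We first flatten the algorithm so that no agent's allocation is much larger than its interim value. The query costs of all the steps then multiply to a polynomial.

\subsection{Further Related Work}

Reductions to Bayesian incentive compatibility extend to multi-dimensional types~\cite{BH11,HKM15,DHKN17}, with a dependence on the size of the type space that is necessary~\cite{GLT19}. Without priors, Pass and Seth~\cite{PS14} extend the lower bound of~\cite{CIL12} to known feasibility constraints, assuming one-way functions. Suksompong~\cite{S17} shows that welfare cannot in general be preserved pointwise up to a constant, even in downward-closed environments. Truthful-in-expectation reductions are known for special classes, including algorithms that verify an integrality gap~\cite{LS11}, packing problems with an FPTAS~\cite{DR14}, and symmetric single-parameter problems~\cite{HWZ11}.

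We use several ideas from earlier work. Replacing reports by surrogates with the same distribution is due to~\cite{HL10}, and comparing a report with sampled replicas comes from~\cite{HKM15}. Gershkov et al.~\cite{GGKMS13} prove that Bayesian and dominant-strategy implementation are equivalent for independent one-dimensional types when computation is unrestricted. The exchanges in Lemma~\ref{lem:sort} are in the spirit of their proof. Lemma~\ref{lem:steer} uses the splitting of posteriors of Aumann and Maschler~\cite{AM95}, and Lemma~\ref{lem:flat} uses a form of Shearer's entropy inequality~\cite{CGFS86}.

\section{Model}

This section fixes notation. Section~\ref{sec:levels} solves a discrete version of the problem, Section~\ref{sec:general} extends the solution to arbitrary priors, and Section~\ref{sec:conclusion} lists what remains open.

\subsection{Preliminaries}

There are $n$ agents. Agent $i$ has value $v_i\ge 0$ for service, drawn independently from a distribution $\Dist_i$ with finite mean. The feasibility constraint $\Alloc\subseteq\{0,1\}^n$ is downward-closed. We assume throughout that it is feasible to serve any one agent alone, that is, agents who can never be served have been removed. An algorithm $A$ is a possibly randomized map from value profiles to $\Alloc$, and $\Wel(A)=\E[\sum_i v_iA_i(v)]$.

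We write $\log x$ for $\max\{1,\log_2x\}$ and $\log^{(r)}$ for its $r$-fold iterate. The least $r\ge1$ with $\log^{(r)}n=1$ is $\log^*n$. We also write $x_+=\max\{x,0\}$.

\subsection{Special Case: Geometric Levels}

In most of the paper a type is a \emph{level} in $[k]=\{0,\dots,k-1\}$, drawn independently for each agent from
\[
\pi(\ell)=\pi_k(\ell)=\frac{2^{k-1-\ell}}{2^k-1}.
\]
Put $\Pi(\ell)=\sum_{t\ge\ell}\pi(t)$. Then $2^{-\ell-1}\le\pi(\ell)\le\Pi(\ell)\le\min\{2\pi(\ell),2^{-\ell}\}$, and $\Pi(\ell)\le3\Pi(\ell+1)$ for $\ell<k-1$. Conditioned on $K$ consecutive levels, $\pi_k$ is a shifted copy of $\pi_K$. For a function $g$ on $[k]$, its \emph{tail average} is $\overline g(m)=\E_{t\sim\pi}[g(t)\mid t\ge m]$.

A \emph{rule} is a randomized map $Y:[k]^n\to[0,1]^n$, which uses fresh coins on each call. We denote its mean by the lower-case letter, $y(t)=\E[Y(t)]$, and its interim allocation by $X_i^Y(\ell)=\E_{t_{-i}}[y_i(\ell,t_{-i})]$. The rule is \emph{monotone} if $y_i(\cdot,t_{-i})$ is nondecreasing for all $i$ and $t_{-i}$.

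\begin{definition}
A \emph{scale} $a$ consists of functions $a_i:[k]\to(0,1]$ with $a_i(\ell)\le a_i(\ell+1)\le3a_i(\ell)$. A rule $Y$ is \emph{$a$-bounded} if $Y_i(t)\le a_i(t_i)$ always. It is \emph{weakly $a$-bounded} if $Y_i(t)\le a_i(k-1)$ always.
\end{definition}

\subsection{Incentive Constraints}\label{sec:incentives}

A mechanism is \emph{dominant strategy incentive compatible} (DSIC) if, for every profile of other reports, reporting truthfully maximizes an agent's expected utility. The expectation is over the mechanism's coins only. This notion, truthfulness in expectation, is the one addressed by the lower bounds of~\cite{CIL12,GLT19}.

Let $x_i(v)$ be the probability that $i$ is served. If $x_i$ is nondecreasing in $v_i$ for every $v_{-i}$, then the expected payment $v_ix_i(v)-\int_0^{v_i}x_i(z,v_{-i})\,dz$ makes the mechanism DSIC~\cite{M81}. This payment can be implemented with one extra run per agent~\cite{APTT04}: rerun the allocation with $v_i$ replaced by a uniform point of $[0,v_i]$, and charge $v_i$ times the difference between $i$'s two allocations. It therefore suffices to construct a monotone allocation rule.

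\subsection{Black-Box Transformations}

A transformation $\Mech$ may query $A$ and sample from each $\Dist_i$. It knows nothing about $\Alloc$ beyond the assumptions above. The resulting mechanism $\Mech_A$ must always return an allocation in $\Alloc$. Its running time is the worst-case cost of one execution, including all preprocessing. Queries, samples, arithmetic operations, and biased coin flips have unit cost.

Our intermediate rules return fractional vectors, and we track their feasibility as follows. A run of a rule with oracle access to $Y$ is \emph{certified} if it exhibits a convex combination of the answers received from $Y$ that is coordinatewise at least its output.

\section{A Transformation for Geometric Levels}\label{sec:levels}

In this section we make a rule monotone while approximately preserving every tail average of every agent's interim allocation.

\begin{theorem}\label{thm:levels}
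Let $k=k_0\ge k_1\ge\dots\ge k_d\ge32$ be powers of two with $k_j\le2^{k_{j+1}}$. Let $0<\beta<1$ and $\Lambda\ge\log n$. Given a scale $a$ and oracle access to an $a$-bounded rule $Y$, one can implement a monotone, weakly $a$-bounded rule $Y^*$ such that, for all $i$ and $m$,
\begin{equation}\label{eq:guarantee}
\overline{X_i^{Y^*}}(m)\ \ge\ \kappa_d\,\overline{X_i^{Y}}(m)-4\beta\,\overline{a_i}(m),\qquad\text{where }\kappa_d=\tfrac14\cdot4000^{-d}.
\end{equation}
A run of $Y^*$ makes at most
\[
C=\big(2^{k_d}\Lambda/\beta\big)^{O(k_d2^{k_d})}\prod_{j<d}\big(2^{k_j}\Lambda/\beta\big)^{O(1)}
\]
calls to $Y$ and takes time polynomial in $n$ and $C$. On every input, it is certified with probability at least $1-(d+1)Ce^{-\Lambda}$.
\end{theorem}

The proof has three steps. First, we show that it is enough to build a rule with a large \emph{envelope}, which is the part of the allocation that survives when the agent raises her report (Lemma~\ref{lem:round}). Second, we obtain a large envelope by repeatedly exchanging levels that are out of order (Lemma~\ref{lem:sort}). This has doubly exponential cost in $k$, so we use it only at the bottom of the recursion. The third step is the main one. Given a rule that is monotone within blocks of $K$ levels, we obtain a large envelope across as many as $2^K$ levels. It combines a correction rule for weak feedback (Lemma~\ref{lem:correct}) with a steering rule for strong feedback (Lemma~\ref{lem:steer}).

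Throughout the section, let
\[
\eps_i=\beta a_i(0)\ \ge\ \beta3^{-k}a_i(k-1).
\]
We estimate conditional means in the following way. Consider an experiment that ends with a call to a weakly $a$-bounded rule $Y$, and an event $B$ of known probability $2^{-O(k)}$. We estimate $\E[Y_i\mid B]$ by averaging $Y_i\one_B/\Pr[B]$ over independent repetitions. With $(2^k/\beta)^{O(1)}$ repetitions, the standard deviation is at most $\eps_i$ times any desired fixed power of $\beta/2^k$. The same repetitions serve all agents and all events, so their number does not depend on $n$.

\subsection{Envelopes and Sorting}

Let $Z$ be a rule. Obtain $t'$ from $t$ by redrawing each coordinate from $\pi$, independently with probability $1/2$. Define
\[
g_i(\ell,t_{-i})=\E[z_i(\ell,t'_{-i})],\qquad
\Env_i^Z(\ell)=\E_{t_{-i}}\Big[\min_{\ell'\ge\ell}g_i(\ell',t_{-i})\Big].
\]
The envelope is nondecreasing in $\ell$. The envelope of a mixture of rules is at least the same mixture of their envelopes. Since redrawing preserves the prior, we also have, for any function $H$,
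\begin{equation}\label{eq:env}
z_i(\ell',t_{-i})\ge H(t_{-i})\ \text{ for all }\ell'\ge\ell\text{ and all }t_{-i}
\quad\Longrightarrow\quad \Env_i^Z(\ell)\ge\E[H].
\end{equation}

\begin{lemma}\label{lem:round}
For every weakly $a$-bounded $Z$ there is a monotone, weakly $a$-bounded rule $Z^*$ with $X_i^{Z^*}(\ell)\ge\frac12\Env_i^Z(\ell)-\eps_i$ for all $i,\ell$. It makes $(2^k\Lambda/\beta)^{O(1)}$ calls to $Z$, and is certified with probability at least $1-e^{-\Lambda}$.
\end{lemma}

\begin{proof}
On input $t$, repeatedly draw $t'$ and call $Z(t')$. Let $\widetilde Z$ be the average answer. Estimate $g_i(\ell,t_{-i})$ by $\widehat g_i(\ell)$, using the event that coordinate $i$ is redrawn and lands on $\ell$. With $e_i=\eps_i/4$, return
\[
Z_i^*(t)=\min\Big\{a_i(k-1),\ \tfrac12\Big(\min_{\ell\ge t_i}\widehat g_i(\ell)-3e_i\Big)_+\Big\}.
\]
Repetitions in which $i$ is not redrawn contribute zero to $\widehat g_i$. The joint law of $(\widehat g_i(\ell))_{\ell}$ therefore does not depend on $t_i$, and $Z^*$ is exactly monotone.

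By Hoeffding's inequality, the stated number of calls puts every $\widehat g_i(\ell)$ and every $\widetilde Z_i$ within $e_i$ of its mean, except with probability $\min\{e^{-\Lambda},\beta3^{-k}/2\}$. The mean of $\widetilde Z_i$ is at least $g_i(t)/2$. So outside the exceptional event,
\[
\tfrac12\min_{\ell\ge t_i}g_i(\ell,t_{-i})-2e_i\ \le\ Z_i^*(t)\ \le\ \big(g_i(t)/2-e_i\big)_+\ \le\ \widetilde Z_i .
\]
The upper bound certifies the run. The exceptional event reduces the expected allocation by at most $\beta3^{-k}a_i(k-1)/2\le\eps_i/2$.
\end{proof}

The next lemma is the base of the recursion.

\begin{lemma}\label{lem:sort}
For every weakly $a$-bounded $Y$ there is a rule $Z$ with $\overline{\Env_i^Z}(m)\ge\frac12\overline{X_i^Y}(m)-\eps_i$ for all $i,m$. It makes $(2^k/\beta)^{O(k2^k)}$ calls to $Y$ and returns one of the answers.
\end{lemma}

\begin{proof}
Let $D=k2^{k+2}$, $\eps_i'=\eps_i/(D+6k)$, and $Y^0=Y$. We define $Y^{j+1}$ from $Y^j$. On input $t$, choose a uniformly random set $U$ of agents. For $i\in U$, let $c_i(\ell)$ be the mean of $y_i^j$ when $i$ has level $\ell$, the other agents in $U$ have fresh levels from $\pi$, and the rest have levels $t_{-U}$. Compute estimates $\widehat c_i$ without reading $t_U$, so that the error $e_i=\max_\ell|\widehat c_i(\ell)-c_i(\ell)|$ has mean at most $\eps_i'$.

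For each $i\in U$, choose $\ell<\ell'$ maximizing $\widehat c_i(\ell)-\widehat c_i(\ell')$. If this difference is positive, exchange mass $2^{-k}$ between the two levels. That is, replace $t_i=\ell$ by $\ell'$ with probability $2^{-k}/\pi(\ell)$, and replace $t_i=\ell'$ by $\ell$ with probability $2^{-k}/\pi(\ell')$. Return the answer of $Y^j$ on the resulting profile. The rule $Z$ runs $Y^j$ for a uniform $j\in[D]$. Each round multiplies the number of calls by $(2^k/\beta)^{O(1)}$.

Fix $i$, and put $W_j(m)=\sum_{\ell\ge m}\pi(\ell)X_i^{Y^j}(\ell)$. Condition on $U$, $t_{-U}$, and the estimates. The exchanges are then independent and preserve $\pi$, so only $i$'s own exchange affects her interim allocation. It adds $2^{-k}(c_i(\ell)-c_i(\ell'))$ to the tail sums with $\ell<m\le\ell'$ and leaves the others unchanged. Any exchanged pair has $c_i(\ell)-c_i(\ell')\ge-2e_i$. Hence
\begin{equation}\label{eq:tails}
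W_{j+1}(0)=W_j(0),\qquad W_{j+1}(m)\ge W_j(m)-2^{-k}\eps_i'.
\end{equation}

Let $V=\max_{\ell\le\ell'}(c_i(\ell)-c_i(\ell'))$ and $\Delta_j=\E[V\mid i\in U]$. If there is no exchange, then $V\le2e_i$. Otherwise the chosen pair has $c_i(\ell)-c_i(\ell')\ge\max\{V-4e_i,-2e_i\}$, which implies $(\ell'-\ell)(c_i(\ell)-c_i(\ell'))\ge V-6ke_i$. Therefore
\[
\sum_mW_{j+1}(m)-\sum_mW_j(m)\ \ge\ 2^{-k-1}(\Delta_j-6k\eps_i').
\]
Each of these sums lies in $[0,kW_0(0)]$. So the average $\Delta$ of $\Delta_0,\dots,\Delta_{D-1}$ is at most $W_0(0)/2+6k\eps_i'$.

The function $g_i$ associated with $Y^j$ is the average of $c_i$ over sets $U\ni i$. Thus $\Env_i^Z(\ell)\ge X_i^Z(\ell)-\Delta$. Because the envelope is nondecreasing,
\[
\overline{\Env_i^Z}(m)\ \ge\ \tfrac12\big(\overline{\Env_i^Z}(m)+\overline{\Env_i^Z}(0)\big)\ \ge\ \tfrac12\overline{X_i^Z}(m)+\tfrac12W_0(0)-\Delta .
\]
By~\eqref{eq:tails}, $\overline{X_i^Z}(m)\ge\overline{X_i^Y}(m)-D\eps_i'$, and the lemma follows.
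\end{proof}

\subsection{Measuring Feedback}

Let $K\ge32$ divide $k$, with $k\le2^K$. The \emph{block} of level $\ell$ is $b(\ell)=\lfloor\ell/K\rfloor$. Through Section~\ref{sec:steer}, $Y$ is a weakly $a$-bounded rule that is \emph{monotone within blocks}: $y_i(\ell,t_{-i})\le y_i(\ell',t_{-i})$ whenever $\ell\le\ell'$ and $b(\ell)=b(\ell')$. Set
\[
T=2^{4K},\qquad\lambda=1/T,\qquad L=2^{2K},\qquad p=2^{-3K-2}.
\]

\paragraph{A noise process.}
Let $R(x,\cdot)$ be the equal mixture of $\pi$ and of $\pi$ conditioned on the block of $x$. Define Markov kernels on $[k]$ by
\[
N=(1-\lambda)I+\lambda R,\qquad S=N^L.
\]
Both are reversible with respect to $\pi$. We call a draw from $S(x,\cdot)$ a \emph{signal} of $x$. Let $\Sigma(\ell)$ consist of level $0$ and the levels in the block of $\ell$. For $\tau\in\Sigma(\ell)$ we have $R(\ell,\tau)\ge2^{-K-1}$, and hence
\begin{equation}\label{eq:signals}
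S(\ell,\tau)\ge L\lambda(1-\lambda)^{L-1}2^{-K-1}\ge p .
\end{equation}
Also $S(\ell,\ell)\ge1/2$ and $(1-\lambda)^T\ge1/4$.

Let $(x^s)_{s=-L}^{T}$ be the stationary chain on $[k]^n$ whose coordinates move independently according to $N$. Define
\[
f^s_{i,\ell}(x_{-i})=\E\big[y_i(\ell,x^T_{-i})\ \big|\ x^s_{-i}=x_{-i}\big].
\]

\paragraph{Guided steps.}
Let $\Far(t)=\{\ell:b(\ell)\le b(t)-5\}$. Types far above $\ell$ are so rare that they can all move to $\ell$ within a single step of the chain without changing its distribution. To implement this, we give each agent a \emph{tag}, which is $\stay$, $\free$, or a level $t$ with $\Far(t)\ne\emptyset$. The tag distribution $\mu$ has $\mu(\stay)=1-\lambda$ and $\mu(t)=\pi(t)/8$, with the remaining mass on $\free$. If $\ell\in\Far(t)$ then $t\ge\ell+4K+1$, so
\begin{equation}\label{eq:capacity}
\sum_{t:\ \ell\in\Far(t)}\mu(t)\ \le\ \lambda\pi(\ell)/8 .
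\end{equation}
Taking $\ell=0$ shows that $\mu(\free)>0$.

A \emph{guided step at time $s\in[T]$} takes a profile $x$, tags $h$, and signals $\sigma\in[k]^n$. It produces a profile $x'$ as follows.
\begin{enumerate}
\item Using only $s$, $\sigma$, and fresh coins, estimate $f^{s-L}_{j,\ell}(\sigma_{-j})$ for all $j$ and $\ell$. For each level $t$ with $\Far(t)\neq\emptyset$, let the \emph{target} $d_j(t)$ be a level in $\Far(t)$ with the largest estimate.
\item Move the agents independently. If $h_j=\stay$, set $x'_j=x_j$. If $h_j=t$, set $x'_j=d_j(t)$. If $h_j=\free$, set $x_j'=\ell$ with probability
\[
\frac{1}{\mu(\free)}\Big(\lambda R(x_j,\ell)-\sum_{t:\ d_j(t)=\ell}\mu(t)\Big).
\]
\end{enumerate}
These probabilities are nonnegative by~\eqref{eq:capacity}, and they sum to one. The estimates are obtained by running the chain for $T-s+L$ steps from $\sigma$ and calling $Y$. Coordinate $j$ ends at $\ell$ with a known probability, which is at least $\lambda\pi(\ell)/2=2^{-O(k)}$. We use $(2^k/\beta)^{O(1)}$ repetitions, so that for each $j$, all $k$ estimates are within $\eps_j$ except with probability $\eps_j/a_j(k-1)$.

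The construction has the following property:
\begin{equation}\label{eq:preserve}
\text{for fixed $x$ and fixed targets, if $h\sim\mu^n$, then $x'$ is one step of the chain from $x$.}
\end{equation}

\paragraph{Feedback.}
Define $u^s_{i,\ell}(\tau;x_{-i},h_{-i})$ to be the mean of $f^{s+1}_{i,\ell}(x'_{-i})$ in a guided step with $\sigma_i=\tau$ and with independent signals $\sigma_j\sim S(x_j,\cdot)$ for $j\ne i$. It does not depend on $x_i$ or $h_i$. By~\eqref{eq:preserve},
\begin{equation}\label{eq:mean}
\E_{h_{-i}}\big[u^s_{i,\ell}(\tau;x_{-i},h_{-i})\big]=f^s_{i,\ell}(x_{-i})\qquad\text{for every }\tau .
\end{equation}
So $i$'s signal has no effect on average over the tags. It may have a large effect once the tags are fixed, and we measure this by
\[
\gamma^s_{i,\ell}(x_{-i})=1-\frac{\E_{h_{-i}}\big[\min_{\tau\in\Sigma(\ell)}u^s_{i,\ell}(\tau;x_{-i},h_{-i})\big]}{f^s_{i,\ell}(x_{-i})}\ \in[0,1],
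\]
with $\gamma=0$ if the denominator vanishes.

For the analysis, fix $i$ and $\ell$ with $X=X_i^Y(\ell)>0$. Along the stationary chain write $F_s=f^s_{i,\ell}(x^s_{-i})$ and $\gamma_s=\gamma^s_{i,\ell}(x^s_{-i})$. Then $(F_s)$ is a nonnegative martingale with mean $X$. Let $Q$ be the law of the chain reweighted by $F_T/X$, and set
\[
w=Q\Big[\frac1T\sum_{s\in[T]}\gamma_s>\frac12\Big].
\]
Thus $w$ is the fraction of the allocation to $(i,\ell)$ that is subject to strong feedback. The two rules below do not depend on the choice of $(i,\ell)$.

\subsection{Weak Feedback: The Correction Rule}

On input $t$, the rule $Z^{\mathrm{cor}}$ independently assigns each agent $j$ a mode and a position $x_j$.
\begin{itemize}
\item With probability $1/8$, provided that $\Far(t_j)\ne\emptyset$, the agent is \emph{far}. Set $h_j=t_j$ and draw $x_j\sim\pi$.
\item With probability $1/8$, the agent is \emph{near}. Choose $c$ uniformly from $\{0,\dots,4\}$. Let $x_j$ be the smaller of $t_j$ and the top level of block $(b(t_j)-c)_+$.
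\item Otherwise the agent is \emph{idle}. Draw $x_j$ from the fixed distribution that makes $x_j\sim\pi$, under the prior, conditional on not being far.
\end{itemize}
The last distribution exists because $\Pr[\text{near},\,x_j=m]\le\Pi(m)/8\le\pi(m)/4$ for every level $m$, while $\Pr[\text{not far}]\ge7/8$. Agents who are not far draw $h_j$ independently from $\mu$ conditioned on $\{\stay,\free\}$. Under the prior, therefore, $(x,h)\sim\pi^n\times\mu^n$.

The rule then draws $s$ uniformly from $[T]$ and draws signals $\sigma_j\sim S(x_j,\cdot)$. It performs a guided step at time $s$, runs the ordinary chain for the remaining $T-s-1$ steps, and returns the answer of $Y$ on the final profile.

\begin{lemma}\label{lem:correct}
$\Env_i^{Z^{\mathrm{cor}}}(\ell)\ \ge\ \frac1{320}\big(\frac12(1-w)X-2^{2-K}X-5\eps_i\big)$.
\end{lemma}

\begin{proof}
Condition on $s,x_{-i},h_{-i}$, whose joint law depends on $t_{-i}$ but not on $t_i$. Write $u(\tau)=u^s_{i,\ell}(\tau;x_{-i},h_{-i})$ and $u_{\min}=\min_{\tau\in\Sigma(\ell)}u(\tau)$. We bound the allocation of each type $t_i\ge\ell$.

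Suppose first that $b(t_i)\le b(\ell)+4$. With probability $1/40$ the agent is near and $c=b(t_i)-b(\ell)$. Her position is then a level $\ell'\ge\ell$ in the block of $\ell$. With probability at least $1/2$ her signal is $\ell'$. Independently, with probability at least $1/4$, her tag is $\stay$ and she does not move afterwards. Since $Y$ is monotone within blocks, her expected allocation is at least $u(\ell')/320\ge u_{\min}/320$.

Suppose next that $\ell\in\Far(t_i)$. With probability at least $\frac18\cdot\frac12\cdot\frac14$ the agent is far, her signal is $0$, and she does not move after reaching her target. Her expected allocation is thus at least
\[
\tfrac1{64}\,\E\big[f^{s+1}_{i,d_i(t_i)}(x'_{-i})\ \big|\ \sigma_i=0\big].
\]
Let $B$ be the union of the following three events, none of which refers to $t_i$:
\begin{enumerate}
\item[(a)] one of the estimates for agent $i$ has error greater than $\eps_i$;
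\item[(b)] $f^{s-L}_{i,\ell}(\sigma_{-i})<4\eps_i$;
\item[(c)] some $\ell'$ has $f^{s-L}_{i,\ell'}(\sigma_{-i})\ge\frac12f^{s-L}_{i,\ell}(\sigma_{-i})$ and $f^{s+1}_{i,\ell'}(x'_{-i})<\frac14f^{s+1}_{i,\ell}(x'_{-i})$.
\end{enumerate}
Outside (a) and (b), the level $\ell'=d_i(t_i)$ satisfies the first inequality in (c). Outside $B$, it therefore violates the second. Put $e=\E[f^{s+1}_{i,\ell}(x'_{-i})\one_B\mid\sigma_i=0]$. The agent's expected allocation is then at least $(u(0)-e)/256$.

In both cases the allocation is at least $(u_{\min}-e)_+/320$. By~\eqref{eq:env}, it remains to bound the means of $u_{\min}$ and $e$ under the prior. The definition of $\gamma$ gives
\[
\E[u_{\min}]=\frac1T\sum_{s\in[T]}\E[F_s(1-\gamma_s)]=X\cdot\E_Q\Big[1-\frac1T\sum_{s\in[T]}\gamma_s\Big]\ \ge\ \tfrac12(1-w)X .
\]

By reversibility and~\eqref{eq:preserve}, the triple $(\sigma_{-i},x_{-i},x'_{-i})$ is distributed as the stationary chain at times $s-L$, $s$, and $s+1$. Event (a) contributes at most $\eps_i$ to $\E[e]$, by our choice of accuracy. Event (b) contributes $\E[F_{s+1}\one\{F_{s-L}<4\eps_i\}]\le4\eps_i$.

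For (c), fix $\ell'$. Under $Q$, the ratio $f^s_{i,\ell'}(x^s_{-i})/F_s$ is a nonnegative supermartingale. By Doob's upcrossing inequality, its expected number of upcrossings of $[\frac14,\frac12]$ is at most $1$. Its expected number of downcrossings is therefore at most $2$. Event (c) for $\ell'$ requires a downcrossing between times $s-L$ and $s+1$. For $s$ in one residue class modulo $L+1$, these time intervals have disjoint interiors. Hence the $Q$-probabilities of these events, summed over $s$, total at most $2(L+1)$. Summing over $\ell'$ and averaging over $s$, event (c) contributes at most $2k(L+1)X/T\le2^{2-K}X$.
\end{proof}

\subsection{Strong Feedback: The Steering Rule}\label{sec:steer}

The rule $Z^{\mathrm{st}}$ reads one bit of each report. Each agent $j$ draws an independent uniform threshold $\theta_j\in[k]$. If $t_j\ge\theta_j$, she becomes \emph{active} with probability $\pi(\theta_j)/(4\Pi(\theta_j))\ge1/8$. An active agent starts at $x_j^0=\theta_j$, and every other agent starts at a fresh draw from $\pi$. Under the prior, $x^0\sim\pi^n$, and the agents are active with probability $1/(4k)$, independently of each other and of $x^0$.

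The rule maintains numbers $q_j^s$, starting from $q_j^0=1/(4k)$. Let $\eta=1/(16(K+1))$. For $s=0,\dots,T-1$, it does the following.
\begin{enumerate}
\item Draw fictitious tags $h^s\sim\mu^n$.
\item For each $j$ with $h_j^s=\stay$ and $q_j^s<1/4$, estimate $u^s_{j,x_j^s}(\tau;x^s_{-j},h^s_{-j})$ for all $\tau\in\Sigma(x_j^s)$, so that the largest error has mean at most $\eps_j$. Choose distinct signals $\tau^+$ and $\tau^-$ with the largest and the smallest estimate. Set
\[
\psi_j(\tau^\pm)=\pm\frac{\eta p}{S(x_j^s,\tau^\pm)},
\]
and set $\psi_j=0$ on other signals. For all remaining agents, set $\psi_j\equiv0$.
\item Draw the signals independently, with
\[
\Pr[\sigma_j=\tau]=S(x_j^s,\tau)\cdot
\begin{cases}
1+\psi_j(\tau)&\text{if $j$ is active,}\\[2pt]
1-\dfrac{q_j^s}{1-q_j^s}\,\psi_j(\tau)&\text{otherwise.}
\end{cases}
\]
Set $q_j^{s+1}=q_j^s(1+\psi_j(\sigma_j))$.
\item Obtain $x^{s+1}$ by a guided step at time $s$ from $(x^s,h^s,\sigma)$.
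\end{enumerate}
Finally, it returns $Y(x^T)$.

Step 3 is well defined, since $\sum_\tau S(x_j^s,\tau)\psi_j(\tau)=0$, since $|\psi_j|\le\eta$ by~\eqref{eq:signals}, and since $q_j^s<1/2$. For the estimates in step 2, we repeatedly draw signals from $S$, perform a guided step from $(x^s,h^s)$, run the chain to time $T$, and call $Y$. The event that $j$ signals $\tau$ and ends at $x_j^s$ has a known probability of at least $p/4$. These simulations do not read who is active. In total, the rule makes $(2^k/\beta)^{O(1)}$ calls.

\begin{lemma}\label{lem:steer}
$\Env_i^{Z^{\mathrm{st}}}(\ell)\ \ge\ \frac1{32}\big(wX-2^{-K}X-32\eps_i\big)$.
\end{lemma}

\begin{proof}
Draw $t$ from the prior. Let the \emph{transcript} consist of $x^0$ and everything generated in steps 1--4. It omits the reports, the thresholds, and who is active. We claim that, given the transcript up to $x^s$, the agents are active independently with probabilities $q_j^s$. This holds at $s=0$. Suppose that it holds at $s$. Averaging the two cases in step 3 shows that the signals are independent with laws $S(x_j^s,\cdot)$, even given steps 1 and 2. Bayes' rule then gives the claim at $s+1$. It also follows that the targets are independent of $h^s$ given the past. By~\eqref{eq:preserve}, $(x^s)$ is the stationary chain, and it is Markov with respect to the transcript.

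Every type $t_i\ge\ell$ is active with $\theta_i=\ell$ with the same probability, which is at least $1/(8k)$. On this event the rule makes no further use of $t_i$. By~\eqref{eq:env} and the claim,
\[
\Env_i^{Z^{\mathrm{st}}}(\ell)\ \ge\ \frac1{8k}\,\E\big[y_i(x^T)\ \big|\ i\text{ active},\,x_i^0=\ell\big]
=\frac12\,\E\big[q_i^T\,y_i(x^T)\ \big|\ x_i^0=\ell\big].
\]
Condition further on $h_i^s=\stay$ for all $s$, an event of probability at least $1/4$. Call the resulting law of the transcript $P$. Under $P$ we have $x_i^s=\ell$ throughout, and $(x^s_{-i})$ is still the stationary chain. Reweighting $P$ by $F_T/X$ gives a law on transcripts that agrees with $Q$ on $(x^s_{-i})_{s\ge0}$, so we also call it $Q$. Then
\begin{equation}\label{eq:steer}
\Env_i^{Z^{\mathrm{st}}}(\ell)\ \ge\ \tfrac18\,\E_P[q_i^TF_T]\ \ge\ \tfrac1{32}\,X\cdot Q[q_i^T\ge1/4].
\end{equation}

We now show that feedback makes $q_i^s$ grow under $Q$. Condition on a transcript up to $x^s$ with $q_i^s<1/4$ and $F_s\ge32\eps_i$. Write $u(\tau)=u^s_{i,\ell}(\tau;x^s_{-i},h^s_{-i})$ and $\psi=\psi_i(\sigma_i)$. Under $P$, given also steps 1 and 2 and the signal $\sigma_i$, the mean of $F_T$ is $u(\sigma_i)$. Therefore
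\[
\E_Q[\psi]=\frac{\eta p}{F_s}\,\E_P\big[u(\tau^+)-u(\tau^-)\big],\qquad
\E_Q[\psi^2]\le\frac{\eta^2p}{F_s}\,\E_P\big[u(\tau^+)+u(\tau^-)\big].
\]
By the accuracy of the estimates and~\eqref{eq:mean},
\[
\E_P\big[u(\tau^+)-u(\tau^-)\big]\ \ge\ \E_P\Big[u(0)-\min_{\tau\in\Sigma(\ell)}u(\tau)\Big]-4\eps_i\ \ge\ \big(\gamma_s-\tfrac18\big)F_s .
\]
Also $\E_P[u(\tau^+)+u(\tau^-)]\le\sum_{\tau\in\Sigma(\ell)}\E_P[u(\tau)]\le(K+1)F_s$. Using $1/(1+\psi)\le1-\psi+2\psi^2$ and $2\eta(K+1)=1/8$, we obtain
\[
\E_Q\big[q_i^s/q_i^{s+1}\big]\ \le\ 1-\eta p\big(\gamma_s-\tfrac14\big)\ \le\ e^{-\eta p(\gamma_s-1/4)}.
\]
Consequently the process
\[
V_s=\frac{q_i^0}{q_i^s}\exp\Big(\eta p\sum_{s'=0}^{s-1}\big(\gamma_{s'}-\tfrac14\big)\Big),
\]
stopped as soon as $q_i^s\ge1/4$ or $F_s<32\eps_i$, is a nonnegative $Q$-supermartingale with $V_0=1$.

Suppose that the average of the $\gamma_s$ exceeds $1/2$ and that neither stopping condition holds at any time up to $T$. Then
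\[
V_T\ \ge\ \frac1k\,e^{\eta pT/4}\ \ge\ 2^{-K}\exp\Big(\frac{2^K}{256(K+1)}\Big)\ \ge\ 2^K,
\]
since $K\ge32$. By Markov's inequality, this case has $Q$-probability at most $2^{-K}$. Next, stopping the $P$-martingale $F_s$ when it first falls below $32\eps_i$ shows that $Q[\min_sF_s<32\eps_i]\le32\eps_i/X$. Finally, once $q_i^s$ reaches $1/4$ it never changes. Hence
\[
Q[q_i^T\ge1/4]\ \ge\ w-2^{-K}-32\eps_i/X,
\]
and~\eqref{eq:steer} completes the proof.
\end{proof}

\subsection{Completing the Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
We use induction on $d$. For $d=0$, apply Lemma~\ref{lem:sort} and then Lemma~\ref{lem:round}. This gives the factor $1/4$, with additive error at most $\frac32\eps_i\le4\beta\,\overline{a_i}(m)$.

For $d\ge1$, let $K=k_1$. For each vector $b$ of block indices, the map $t'\mapsto Y(Kb+t')$ is a rule on $[K]^n$, bounded by the scale $a_i(Kb_i+\cdot)$. Let $Y_b^*$ be its transformation under the induction hypothesis. Define $Y'(t)=Y_b^*(t-Kb)$, where $b$ is the vector of blocks of $t$. This rule is weakly $a$-bounded and monotone within blocks. Conditional on $b$, the profile $t-Kb$ has law $\pi_K^n$. The event $t_i\ge m$ is then either empty or a tail of $i$'s block. So
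\[
\E\Big[\one\{t_i\ge m\}\big(y_i'(t)-\kappa_{d-1}y_i(t)+4\beta a_i(t_i)\big)\ \Big|\ b\Big]\ge0 .
\]
Averaging over $b$ shows that $Y'$ satisfies~\eqref{eq:guarantee} with $\kappa_{d-1}$ in place of $\kappa_d$.

Let $Z$ be the equal mixture of the correction and steering rules built from $Y'$. Write $X=X_i^{Y'}(\ell)$. Whatever the value of $w$, Lemmas~\ref{lem:correct} and~\ref{lem:steer} give
\[
\Env_i^Z(\ell)\ \ge\ \frac{X}{1280}-2^{-K}X-\eps_i\ \ge\ \frac{X}{2000}-\eps_i ,
\]
and this is trivial if $X=0$. Let $Y^*$ be the result of applying Lemma~\ref{lem:round} to $Z$. Then $X_i^{Y^*}(\ell)\ge X_i^{Y'}(\ell)/4000-\frac32\eps_i$. Taking tail averages gives~\eqref{eq:guarantee}, because $4/4000+3/2\le4$.

The rule $Y^*$ makes $(2^k\Lambda/\beta)^{O(1)}$ calls to $Y'$, which yields the bound $C$. Every construction other than Lemma~\ref{lem:round} returns one answer of its oracle. That lemma is invoked at most $(d+1)C$ times, and the whole run is certified if each invocation is.
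\end{proof}

\section{A Transformation for General Priors}\label{sec:general}

We can now prove our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for all $n$ and all integers $r\ge1$. There is a DSIC black-box transformation $\Mech$ for $n$ single-parameter agents, with running time $O(n^{c\log^{(r)}n})$, such that
\[
\Wel(\Mech_A)\ \ge\ 2^{-cr}\,\Wel(A)
\]
for every product prior, every downward-closed $\Alloc$ containing the singletons, and every algorithm $A$. In particular, there is a polynomial-time DSIC transformation with loss $2^{O(\log^*n)}$.
\end{theorem}

We may assume that $r\le\log^*n$. We may also assume that $n$ exceeds a large absolute constant, since serving a highest bidder loses at most a factor of $n$.

\subsection{Construction}

\paragraph{Parameters.}
Let $k=k_0$ be the least power of two that is at least $\max\{32,2\log n\}$. Let $k_{j+1}$ be the least power of two that is at least $\max\{32,\log k_j\}$. Set
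\[
d=r+1,\qquad\rho=\frac1r,\qquad\delta=n^{-2},\qquad\Gamma=e^2n^{4\rho},\qquad\beta=\frac{\kappa_d\,\rho}{32k\Gamma},\qquad\Lambda=(\log n)^3 .
\]

\paragraph{From values to levels.}
Given $v_i$, draw $2^k-2$ replicas from $\Dist_i$. Rank all $2^k-1$ values from the largest to the smallest, breaking ties uniformly. Define $t_i\in[k]$ by requiring that $t_i\ge\ell$ exactly when the rank of $v_i$ is at most $2^{k-\ell}-1$. For fixed replicas and tie-breaking order, $t_i$ is nondecreasing in $v_i$. If $v_i\sim\Dist_i$, the rank is uniform and independent of the sorted values, so $t_i\sim\pi$.

We can also sample a value conditional on its level. Sort $2^k-1$ fresh samples, and choose a uniform rank belonging to that level. Let $Y^0(t)$ be the rule that samples all values in this way and calls $A$. Write $X_i^0=X_i^{Y^0}$. Then $X_i^0(\ell)=\Pr[A_i(v)=1\mid t_i=\ell]$.

\paragraph{Flattening.}
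Without reading the reports, estimate each $X_i^0(\ell)$ from polynomially many calls to $Y^0$, and add $\delta/2$. Call the result $\widehat X_i(\ell)$. With probability at least $1/2$ the estimates are \emph{good}, meaning that $X_i^0\le\widehat X_i\le X_i^0+\delta$ for all $i$. Define
\[
a_i(\ell)=\min\Big\{1,\ 2\Gamma\max_{m\le\ell}\overline{\widehat X_i}(m)\Big\}.
\]
This is always a scale, because $\Pi(m)\le3\Pi(m+1)$. If the estimates are good then $a_i(\ell)\ge\min\{1,\Gamma X_i^0(\ell)\}$, because $\Pi(\ell)\le2\pi(\ell)$.

The \emph{flattened rule} $Y$ repeats the following $n^4$ times on input $t$: keep each coordinate independently with probability $\rho$, redraw the others from $\pi$, and call $Y^0$. It averages the answers and truncates coordinate $i$ at $a_i(t_i)$. Thus $Y$ is $a$-bounded. Let $Y^*$ be the rule obtained from $Y$ by Theorem~\ref{thm:levels}.

\paragraph{The mechanism.}
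The mechanism $\Mech_A$ computes the levels $t$ and runs one of three branches, chosen uniformly.
\begin{enumerate}
\item Run $Y^*(t)$. If the run is certified, its output is dominated by an explicit convex combination of allocations returned by $A$. Sample from that combination, and drop agents at random so that $i$ is served with probability exactly $Y_i^*(t)$. If the run is not certified, serve nobody.
\item Choose a uniformly random agent $i$, and serve her alone with probability $t_i/k$.
\item Serve an agent with the highest reported value, breaking ties by index.
\end{enumerate}
Every outcome is feasible. Payments are computed as in Section~\ref{sec:incentives}.

\subsection{Analysis}

We first check the running time and incentives, and then turn to welfare.

\begin{lemma}\label{lem:time}
The mechanism runs in time $n^{O(\log^{(r)}n)}$ and is DSIC. The first two branches together form a monotone rule on levels.
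\end{lemma}

\begin{proof}
Induction gives $k_j=O(\log^{(j+1)}n)$ with an absolute constant. Hence $\sum_{j\le d}k_j=O(\log n)$. Also $2^{k_d}\le\max\{2^{32},k_r^2\}$, so $k_d2^{k_d}=O(k_r^3)=O(\log^{(r)}n)$. Since $1/\beta\le n^{4/r}2^{O(r)}\log n$ and $r\le\log^*n$,
\[
\prod_{j<d}\big(2^{k_j}\Lambda/\beta\big)^{O(1)}=n^{O(1)}\cdot2^{O(r^2)}\cdot(\log n)^{O(r)}=n^{O(1)} .
\]
Thus $C=n^{O(\log^{(r)}n)}$. Flattening and payments add polynomial factors.

A run of $Y^*$ is uncertified with probability at most $(d+1)Ce^{-\Lambda}\le\delta$. The rule $Y^*$ is monotone for every value of the estimates. So raising $t_i$ by one lowers $i$'s probability of service in branch 1 by at most $\delta$. It raises her probability in branch 2 by $1/(nk)\ge\delta$. The two branches together are therefore monotone in $t_i$ for every $t_{-i}$, and hence monotone in $v_i$ for every $v_{-i}$. Branch 3 is monotone as well.
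\end{proof}

The next lemma shows that flattening costs only a factor of $O(r)$.

\begin{lemma}\label{lem:flat}
If the estimates are good, then $X_i^Y(\ell)\ge\rho X_i^0(\ell)/2-\delta$ for all $i$ and $\ell$.
\end{lemma}

\begin{proof}
Write $X=X_i^0(\ell)$. We may assume that $X\ge\delta$. Let $g(t_{-i})$ be the mean of $y_i^0(\ell,\cdot)$ after each coordinate of $t_{-i}$ is kept with probability $\rho$ and redrawn otherwise. Let $P$ be the law with density $y_i^0(\ell,\cdot)/X$ with respect to $\pi^{n-1}$. Its relative entropy is at most $\ln(1/X)\le2\ln n$.

By the chain rule, this relative entropy equals $\sum_{j\ne i}H_j$, where $H_j$ is the expected relative entropy of coordinate $j$ given all earlier coordinates. By convexity, conditioning on fewer coordinates cannot increase that term. So the marginal of $P$ on a set $U$ has relative entropy at most $\sum_{j\in U}H_j$. The function $g/X$ is the average of the densities of these marginals, over a random $U$ that contains each $j$ with probability $\rho$. Convexity now gives
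\[
\E\big[(g/X)\ln(g/X)\big]\le2\rho\ln n .
\]
Since $x\ln x\ge-1$, it follows that $\E[(g/X)\one\{g>\Gamma X\}]\le(2\rho\ln n+1)/\ln\Gamma=1/2$. Therefore $\E[\min\{g,a_i(\ell)\}]\ge X/2$.

Before truncation, coordinate $i$ of $Y(\ell,t_{-i})$ has mean at least $\rho g(t_{-i})$ and standard deviation at most $\delta$. After truncation, its mean is at least $\rho\min\{g(t_{-i}),a_i(\ell)\}-\delta$.
\end{proof}

Let $G_i(\ell)$ be the probability, given $t_i=\ell$, that the mechanism selects one of the first two branches and serves $i$. By Lemma~\ref{lem:time}, $G_i$ is nondecreasing. Put $\alpha=\kappa_d\rho/24=2^{-O(r)}$.

\begin{lemma}\label{lem:interim}
For all $i$ and $m$, $\overline{G_i}(m)\ge\alpha\,\overline{X_i^0}(m)-\delta$.
\end{lemma}

\begin{proof}
Suppose that the estimates are good. Choose $m'\le m$ maximizing $\overline{X_i^0}(m')$, and call the maximum $\xi$. For $t\ge m'$ we have $a_i(t)\le2\Gamma\big(\delta+\sum_{j=m'}^t\overline{X_i^0}(j)\big)$. For $j\ge m'$ we have $\Pi(j)\overline{X_i^0}(j)\le\Pi(m')\xi$. Together these give $\overline{a_i}(m')\le2\Gamma(\delta+k\xi)$. By the monotonicity of $Y^*$, Theorem~\ref{thm:levels}, and Lemma~\ref{lem:flat},
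\[
\overline{X_i^{Y^*}}(m)\ \ge\ \overline{X_i^{Y^*}}(m')\ \ge\ \kappa_d(\rho\xi/2-\delta)-8\beta\Gamma(\delta+k\xi)\ \ge\ \kappa_d\rho\,\xi/4-2\delta .
\]
Uncertified runs cost at most another $\delta$. With probability at least $1/6$, the estimates are good and branch 1 is selected. Since $\xi\ge\overline{X_i^0}(m)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to compare welfare. Let $\Mech_i$ indicate that the mechanism serves $i$. Fix $z\ge0$ and put $q_i=\Pr[v_i>z]$. We claim that
\begin{equation}\label{eq:layer}
\Pr[A_i=1,\ v_i>z]\ \le\ \frac{128}{\alpha}\Pr[\Mech_i=1,\ v_i>z]+\min\{q_i,1/n\}.
\end{equation}
This is immediate if $q_i\le1/n$. Otherwise let $m=(\lfloor\log_2(1/q_i)\rfloor-2)_+$. Then $q_i>2^{-m-3}$ and $m+4<k$. Moreover, $q_i\le2^{-m-2}$ unless $m=0$.

Given any value $v_i>z$, we have $t_i\ge m$ with probability at least $1/2$. This is clear for $m=0$. For $m>0$, the expected number of replicas above $z$ is at most $2^{k-m-2}$, whereas $t_i<m$ requires at least $2^{k-m}-1\ge2^{k-m-1}$ of them. The replicas are independent of $A(v)$, so
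\[
\Pr[A_i=1,\ v_i>z]\ \le\ 2\Pr[A_i=1,\ t_i\ge m]\ \le\ 2^{1-m}\,\overline{X_i^0}(m).
\]

Conversely, given any level $t_i\ge m+4$, we have $v_i>z$ with probability at least $1/2$. Indeed, the rank of $v_i$ is less than $2^{k-m-4}$. The number of the $2^k-1$ values that exceed $z$ is independent of this rank. It is binomial with mean at least $2^{k-m-4}$, and a binomial variable is at least the floor of its mean with probability at least $1/2$. The first two branches depend on $v_i$ only through $t_i$, so
\[
\Pr[\Mech_i=1,\ v_i>z]\ \ge\ \tfrac12\Pi(m+4)\,\overline{G_i}(m+4)\ \ge\ 2^{-m-6}\,\overline{G_i}(m).
\]
Combining the last two displays with Lemma~\ref{lem:interim} proves~\eqref{eq:layer}, because the additive error is $2^{1-m}\delta/\alpha\le2\delta/\alpha\le1/n$.

By independence,
\[
\sum_i\min\{q_i,1/n\}\ \le\ \min\Big\{1,\sum_iq_i\Big\}\ \le\ 2\big(1-e^{-\sum_iq_i}\big)\ \le\ 2\Pr\big[\max_iv_i>z\big].
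\]
Sum~\eqref{eq:layer} over $i$ and integrate over $z$. Since branch 3 contributes $\frac13\E[\max_iv_i]$ to the welfare,
\[
\Wel(A)\ \le\ \frac{128}\alpha\,\Wel(\Mech_A)+2\,\E\big[\max_iv_i\big]\ \le\ \Big(\frac{128}\alpha+6\Big)\Wel(\Mech_A).\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For single-parameter agents with independent values and downward-closed constraints, any algorithm can be made truthful in dominant strategies in polynomial time, at a loss of $2^{O(\log^*n)}$ in expected welfare. The loss becomes a constant if the exponent of the running time may grow like any fixed iterate of the logarithm.

Whether constant loss is possible in strictly polynomial time remains open. Our recursion loses a constant factor at each depth, so removing the dependence on $\log^*n$ would require treating all distances between levels together. Our mechanisms also rely on averaging over their own coins. Can a deterministic or universally truthful transformation improve on the logarithmic loss?

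\end{document}
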